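# Foliations of minimal numerical dimension on varieties of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathscr F$ be a foliation of rank $r$, of any codimension and with arbitrary singularities, on a projective manifold of general type. Suppose that $\nu(K_{\mathscr F})=r$ and that $K_{\mathscr F}$ is positive along the leaves on a Zariski open set. We prove that, up to a generically finite cover, $\mathscr F$ is the sum of a factor of a product and a tautological foliation on a Shimura variety. The converse holds on a suitable birational model.

## 1. Introduction

The birational classification of foliations is organized by the positivity of the canonical class $K_{\mathscr F}$. On surfaces its last step is a theorem of Brunella and McQuillan [Bru03, McQ08].

**Theorem 1.1.** *A foliation with non-big canonical class on a surface of general type is birational to an isotrivial fibration or to a Hilbert modular foliation.*

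Golota [Gol21] began to extend this theorem to codimension one foliations in higher dimension. He treated foliations of positive algebraic rank on threefolds. Using Touzet's structure theorem [Tou16], he also treated purely transcendental foliations that are regular in codimension two. He asked how small $\nu(K_{\mathscr F})$ can be on a variety of general type.

The minimum is the rank of $\mathscr F$. We study the foliations attaining it, in every codimension and with no restriction on singularities. The models are the following.

**Definition 1.2.** A foliation $\mathscr F$ on $X$ is *standard* if there is a dominant, generically finite rational map
$$Z_1\times Z_2\times \Gamma\backslash(D_1\times D_2)\dashrightarrow X$$
under which $\mathscr F$ pulls back to $T_{Z_1}\oplus T_{D_1}$. Here the $Z_i$ are projective manifolds, the $D_i$ are bounded symmetric domains, and $\Gamma\subset \operatorname{Aut}^0(D_1)\times\operatorname{Aut}^0(D_2)$ is a torsion-free arithmetic lattice. Any factor may be a point.

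Write $T_{ac}$ for the absolutely continuous part of a current $T$, and fix a Kähler form $\omega$.

- We call $K_{\mathscr F}$ *positive along the leaves* if some closed positive current $T\in c_1(K_{\mathscr F})$ satisfies $T_{ac}|_{\mathscr F}\ge c\,\omega|_{\mathscr F}$ on a dense Zariski open set, with $c$ a positive continuous function on that set.
- A *null complement* of $\mathscr F$ is a saturated subsheaf $\mathscr G\subset T_X$, generically complementary to $\mathscr F$, on which $T_{ac}$ vanishes almost everywhere for every closed positive $T\in c_1(K_{\mathscr F})$.

**Theorem A.** *Let $\mathscr F$ be a foliation of rank $r$, with $0<r<\dim X$, on a projective manifold $X$ of general type. The following are equivalent.*

1. *On some smooth projective model of $X$, $\nu(K_{\mathscr F})=r$ and $K_{\mathscr F}$ is positive along the leaves.*
2. *On some such model, $\mathscr F$ has a null complement.*
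3. *$\mathscr F$ is standard.*

Negative curvature makes the positivity hypothesis automatic.

**Corollary 1.3.** *Let $X$ be a projective manifold of general type with a generically immersive map to a Kähler manifold of nonpositive bisectional and negative holomorphic sectional curvature, such as a smooth quotient of a bounded symmetric domain. Then every foliation on $X$ with $\nu(K_{\mathscr F})\le\operatorname{rk}\mathscr F$ is standard.*

The proof of Theorem A starts from a statement that holds for all foliations.

**Theorem B.** *For every foliation $\mathscr F$ on a projective manifold of general type, there is a closed positive $T\in c_1(K_{\mathscr F})$ with $T_{ac}|_{\mathscr F}>0$ almost everywhere. In particular, $\nu(K_{\mathscr F})\ge \operatorname{rk}\mathscr F$.*

So in codimension one, $\nu(K_{\mathscr F})=r$ means exactly that $K_{\mathscr F}$ is not big.

We have not been able to remove the positivity hypothesis from (1). Theorem B gives positivity almost everywhere, whereas we need it to be locally uniform. On surfaces this comes from the continuity of the leafwise Poincaré metric and from McQuillan's theorem on parabolic leaves [Bru03]. We do not treat the range $r<\nu(K_{\mathscr F})<\dim X$.

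Finding a second foliation in the kernel of a leafwise curvature is Brunella's idea. We replace his Poincaré metric by Bergman kernels, using Berndtsson's positivity theorem [Ber06], Tsuji's iteration [Tsu06], and a variant of Ilyashenko's covering tubes [Ily98]. The symmetric factors come from a version of the theorem of Nadel and Frankel [Nad90, Fra95] on universal covers of canonically polarized manifolds; see [KLW] for finite-volume quotients of certain bounded domains. Our quotients are noncompact and our metrics need not be complete, so we give a different proof.

Section 2 contains preliminaries, and Section 3 proves Theorem B. Section 4 constructs the null complement and a product structure on a covering space. Section 5 determines the automorphisms of this product. Section 6 proves Theorem A and Corollary 1.3.

## 2. Preliminaries

Throughout, $X$ is a complex projective $n$-fold of general type, and $\mathscr F$ has rank $r$ and codimension $q$.

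A *weight* $\psi$ on a line bundle stands for the singular metric $e^{-\psi}$. We fix a very ample divisor $A$, a Fubini–Study weight $\psi_A$, and $\omega=dd^c\psi_A$. We abbreviate plurisubharmonic to psh.

### 2.1. Numerical dimension

For $L$ pseudoeffective, put $\nu(L)=\max\{k:\langle L^k\rangle\ne0\}$, using the movable product of [BDPP13]. This is at most Nakayama's numerical dimension, and our results hold for either definition.

**Proposition 2.1** ([Bou02, BEGZ10, BFJ09]).

1. *For a closed positive $T\in c_1(L)$, with non-pluripolar powers $\langle T^k\rangle$,*
$$\int T_{ac}^k\wedge\omega^{n-k}\le\int\langle T^k\rangle\wedge\omega^{n-k}\le\langle L^k\rangle\cdot A^{n-k}.$$
2. *If $L$ is big, the movable class $\theta=\langle L^{n-1}\rangle$ vanishes on every prime divisor in the augmented base locus $\mathbf B_+(L)$. It is positive on every pseudoeffective $P$ with $\nu(P)\ge1$.*

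The last assertion follows from $\theta\cdot P\ge\langle L^{n-1}\cdot P\rangle\ge\varepsilon\langle A^{n-1}\cdot P\rangle$.

### 2.2. Foliations

Leaves are taken in $X^{\rm reg}=X\setminus\operatorname{Sing}\mathscr F$. Let $N^*$ be the determinant of the conormal sheaf, so that $K_X=K_{\mathscr F}+N^*$. A flow box has coordinates $(w,z)$ and plaques $z=\text{const}$.

Almost every leaf has trivial holonomy, because a nontrivial holonomy germ fixes only a proper analytic set. On such a leaf $N^*$ has a flat trivialization.

For a weight $\psi$ on a line bundle $E$ and a leaf $L$, put
$$\mathcal H_L(\psi)=\Big\{s\in H^0(L,K_L+E):\int_L|s|^2e^{-\psi}<\infty\Big\}.$$
The *Bergman kernel* is $B(\psi)=\sum|s_i|^2$, for an orthonormal basis $(s_i)$. It increases with $\psi$. We identify weights that agree almost everywhere.

### 2.3. Meromorphic maps

**Theorem 2.2** (Rothstein, Shiffman; see [Shi89] and [JP03, §§3–4]). *Let $V$ be a nonempty open subset of a connected complex manifold $Y$, let $T$ be a polydisc, and let $h:V\times T\to X$ be holomorphic. If $h(\cdot,z)$ extends meromorphically to $Y$ for almost every $z$, then $h$ extends meromorphically to $Y\times T$.*

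The references treat functions on domains in affine space. The stated form follows by using chains of coordinate balls.

**Theorem 2.3** ([KO75, Theorem 2]). *A generically submersive meromorphic map from the complement of a proper analytic subset of a complex manifold to a projective variety of general type extends meromorphically.*

Let $\Delta$ be a reduced simple normal crossing divisor, possibly empty, and let $\delta\in(0,1]$ be rational. For $k$ large and divisible, multiply a basis of $H^0(k(K_X+(1-\delta)\Delta)-A)$ by the basis of $H^0(A)$ defining $\psi_A$. We call the resulting meromorphic $k$-canonical forms $s_j$ a *$(\Delta,\delta)$-system*. Its volume form is $v=(\sum|s_j|^2)^{1/k}$.

**Lemma 2.4.** *Let $h$ be a meromorphic map of maximal rank from the unit $n$-polydisc to $X$, with all $h^*s_j$ holomorphic. Then $h^*v$ is at most $C$ times the Poincaré volume form, with $C$ independent of $h$.*

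*Proof.* Let the sections $\sigma_i$ define the components of $\Delta$, and put $v'=v\exp(\varepsilon\sum\|\sigma_i\|^{2\delta})$ with $\varepsilon$ small. Away from $\Delta$ and the base locus, we have $dd^c\log v'>0$ and $(dd^c\log v')^n\ge cv'$.

Let $P$ be the Poincaré volume form of a slightly smaller polydisc. Let $g\not\equiv0$ be holomorphic and vanish where $h$ is indeterminate or $h^*v'$ is not smooth and positive. The function $\log(h^*v'/P)+\eta\log|g|^2$ attains its maximum at a point where it is smooth. There $dd^c\log h^*v'\le dd^c\log P$, so $h^*v'\le CP$. Now let $\eta\to0$ and let the radius tend to $1$. ∎

We fix a system with $\Delta=\emptyset$ and denote its volume form by $v_0$.

## 3. Pluricanonical forms on the leaves

### 3.1. Variation of Bergman kernels

**Proposition 3.1.** *Let $U\subset X^{\rm reg}$ be a dense affine open set, and let $\psi$ be a psh weight on $E$.*

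1. *For almost every leaf $L$, the manifold $L\cap U$ is Stein.*
2. *Let $P$ be a holomorphic differential operator along the plaques of a flow box. Then the logarithm of the norm of the functional $s\mapsto Ps(x)$ on $\mathcal H_{L_x}(\psi)$ agrees almost everywhere with a psh function of $x$, or with $-\infty$.*

*In particular, $\log B(\psi)$ is a psh weight on $K_{\mathscr F}+E$ over $X$, unless $B(\psi)=0$.*

*Proof.* Take a germ $p$ of a submersion to $\mathbb C^q$ defining $\mathscr F$. Its domain of existence over $U$ is locally pseudoconvex, hence Stein [DG60]. The form $dp_1\wedge\dots\wedge dp_q$ is a section of the pullback of the line bundle $N^*$. Removing its zero divisor leaves a Stein manifold $W$, on which $p$ is a submersion.

A submersive first integral continues along every leafwise path. Therefore the components of the fibres of $p$ are holonomy covers of leaves of $\mathscr F|_U$. This proves (1).

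For (2), compute the norms on these covers. This changes nothing on almost every leaf, since $L^2$ sections extend across $L\setminus U$. The norm is upper semicontinuous, by Montel's theorem and Fatou's lemma.

We derive the mean value inequality as in [GZ15]. Given a holomorphic disc $x(t)$, pull back $W$ by $t\mapsto p(x(t))$. Take an extremal section of norm one on the central fibre, zero on the other components. The optimal Ohsawa–Takegoshi theorem extends it to a holomorphic family $s_t$ such that the mean of $\|s_t\|^2$ over the disc is at most one. Now average
$$\log\|P_{x(t)}\|^2\ge\log|Ps_t(x(t))|^2-\log\|s_t\|^2$$
and apply Jensen's inequality.

Cauchy estimates on plaques give local upper bounds on $X^{\rm reg}$, so the psh function extends across $X^{\rm reg}\setminus U$. Finally, psh weights extend across $\operatorname{Sing}\mathscr F$, which has codimension at least two. ∎

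**Lemma 3.2.** *There are $k_0\in\mathbb N$ and $c>0$, depending only on $(X,\omega)$, with the following property. Let $\Sigma$ be a Stein $d$-manifold immersed in $X$, and let $\psi$ be a weight over $\Sigma$ with $dd^c\psi\ge k\omega$ and $k\ge k_0$. Then the Bergman kernel of $(\Sigma,\psi)$ is at least $ck^d\omega^de^{\psi}$.*

*Proof.* Fix $x\in\Sigma$ with $\psi(x)>-\infty$. Choose, from a compact family, coordinates $y$ on $X$ that are centred and orthonormal at the image of $x$, with $dy_1,\dots,dy_d$ orthonormal on $T_x\Sigma$. Put $R=C_0k^{-1/2}$.

Consider the component of $\Sigma\cap\{|y|<R\}$ through $x$, and remove the zero divisor of $dy_1\wedge\dots\wedge dy_d$. Apply the Ohsawa–Takegoshi–Manivel theorem [Dem00] to the discrete set $y_1=\dots=y_d=0$, with data supported at $x$. We get a section $s$ with
$$|s(x)|^2=k^d\omega^de^{\psi}(x),\qquad \|s\|^2\le C.$$
It extends across the removed divisor.

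Let $\kappa$ be a cutoff on the unit ball, equal to one near zero. Solve $\bar\partial u=\bar\partial(\kappa(y/R)s)$ on $\Sigma$ with the weight
$$\psi+d\cdot\kappa(y/R)\log(|y|^2/R^2).$$
For large $C_0$ its curvature is at least $k\omega/2$. Hörmander's estimate gives $\|u\|^2\le C$ and $u(x)=0$. The section $\kappa(y/R)s-u$ proves the bound. ∎

### 3.2. Removing the conormal bundle

Define weights on $K_{\mathscr F}$, $K_X$ and $N^*$ by
$$\varphi_0=\log(\omega|_{\mathscr F})^r,\qquad \chi_0=\log\omega^n,\qquad u=\chi_0-\varphi_0 .$$
Write $\varphi_0$ as a smooth weight plus a function $\lambda\le0$. Then $\lambda$ is quasi-psh. Locally $\lambda=\log\sum|f_i|^2+O(1)$, where the $f_i$ are the coefficients of a generator of $\det\mathscr F\subset\Lambda^rT_X$.

Call a weight *admissible* if it is a smooth weight plus $c\lambda$, with $c\ge0$. The next lemma is an instance of the mass transport principle of ergodic theory.

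**Lemma 3.3.** *Let $\psi$ and $\psi'$ be admissible weights on $E$ and $E-N^*$. Suppose that $B(\psi)>0$ almost everywhere and $\int_XB(\psi)e^{-\psi'}<\infty$. Then $B(\psi')>0$ almost everywhere.*

*Proof.* Let $K(y,x)$ be the reproducing kernel of $\mathcal H_L(\psi)$. The pairs of points lying on a common leaf are covered by countably many holonomy charts $(w,w',z)$. On these charts
$$I(x,y)=|K(y,x)|^2e^{-\psi(x)-\psi'(y)}$$
is a density: it is a leafwise volume form in $x$ and a volume form of $X$ in $y$. Integrating in $x$ gives $B(\psi)(y)e^{-\psi'(y)}$. So $I$ has finite mass.

Holonomy identifies $N_y^*$ with $N_x^*$. Thus $I$ is also a volume form of $X$ in $x$ and a leafwise volume form in $y$. By Fubini's theorem, its integral in $y$ is finite for almost every $x$. This says that $K(\cdot,x)/\vartheta\in\mathcal H_L(\psi')$, where $\vartheta$ is a flat generator of $N^*|_L$. This section is nonzero whenever $B(\psi)(x)>0$. ∎

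**Lemma 3.4.** *If $\psi$ is admissible and $0<\varepsilon<1$, then $\int_XB(\psi)e^{-\psi+u+\varepsilon\lambda}<\infty$.*

*Proof.* Multiplication by sections of $kA$ gives $B(\psi)\le CB(\psi+k\psi_A)e^{-k\psi_A}$. So we may assume that $\psi$ is psh, and then that $g=\log B(\psi)$ is psh. Let $c\lambda$ be the singular part of $\psi$.

Let $F$ be a prime divisor on a smooth model $\beta:X'\to X$, with log discrepancy $a_F$. Let $\operatorname{ord}_F$ denote the generic Lelong number, normalized by $\operatorname{ord}_F\log|f|^2=\operatorname{ord}_Ff$. Near a general point of $F$, choose a flow box with $F=\{x_1=0\}$, where $x_1$ is a leafwise or a transverse coordinate.

Apply the mean value inequality in a plaque, with radius $|x_1|/2$ in the variable $x_1$ if it is leafwise. This bounds $B(\psi)e^{-\psi}$ by $|x_1|^{-2}$ times a smooth leafwise volume form. The transverse volume form $e^u$ is bounded, because it is the determinant of the quotient metric induced by the bounded form $\beta^*\omega$. Multiplying these two bounds gives
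$$\operatorname{ord}_Fg\ge(c+1)\operatorname{ord}_F\lambda-a_F. \tag{3.1}$$

Demailly's approximation [Dem92] gives weights $g_j\ge g-C_j$ with analytic singularities and
$$\operatorname{ord}_Fg_j\ge\max(0,\operatorname{ord}_Fg-a_F/j).$$
Fix $j>(c+1)/\varepsilon$. Then for every $F$,
$$\operatorname{ord}_Fg_j-(c+1-\varepsilon)\operatorname{ord}_F\lambda>-a_F.$$
If $\varepsilon\operatorname{ord}_F\lambda>a_F/j$, this follows from (3.1). Otherwise it follows from $(c+1)\operatorname{ord}_F\lambda<a_F$. Checking on a log resolution, we conclude that $e^{g_j-(c+1-\varepsilon)\lambda}$ is locally integrable. ∎

**Proposition 3.5.** *There are a psh weight $\varphi$ on $K_{\mathscr F}$ and an integer $m\ge2$ such that, for almost every leaf $L$,*
$$\mathcal H_L((m-1)\varphi)\supset\sigma_L\cdot H^0(X,A)$$
*for some nonzero $\sigma_L\in H^0(L,mK_L-A)$.*

*Proof.* *Step 1: Descent.* Since $K_X$ is big, it has a weight $\chi\le\chi_0$ with $dd^c\chi\ge2\eta\omega$ for some $\eta>0$. Choose $\varepsilon\in(0,1)$ with $\varepsilon\, dd^c\lambda\ge-\eta\omega$. For $0\le b\le l-1$ put
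$$\psi_b=(l-1)\varphi_0+bu-\psi_A+(r+b\varepsilon)\lambda .$$
These weights are admissible, and $\psi_b-\psi_{b-1}=u+\varepsilon\lambda$.

The weight $\psi_{l-1}$ dominates $(l-1)(\chi+\varepsilon\lambda)+r\lambda-\psi_A$, whose curvature is at least $k_0\omega$ for large $l$. Fix such an $l$. By Lemma 3.2, $B(\psi_{l-1})>0$ almost everywhere. Lemmas 3.3 and 3.4 now give, by descending induction, $B(\psi_0)>0$ almost everywhere.

*Step 2: A pointwise bound.* Put $t^2=e^{\lambda(x)}$. On a ball of radius $ct$ about $x$, a local generator of $\det\mathscr F$ changes by a small fraction of its length. So the leaf through $x$ contains a graph of bounded slope over an $r$-ball of radius $c't$. On this graph $\psi_0$ has bounded oscillation. The mean value inequality gives
$$B(\psi_0)\le Ct^{-2r}e^{\varphi_0+\psi_0}=Ce^{l\varphi_0-\psi_A}.$$
Hence $\varphi'=(\log B(\psi_0)+\psi_A-\log C)/l$ satisfies $\varphi'\le\varphi_0$, and $dd^c\varphi'\ge\omega/l$ on almost every leaf.

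*Step 3: A psh majorant.* Following [Tsu06], put $\tau_0=k_0\psi_A$ and $\tau_{k+1}=\log B(\tau_k)$. Lemma 3.2 and the inequality $\varphi_0\ge\varphi'$ give, by induction,
$$\tau_k\ge k\varphi'+k_0\psi_A+r\log k!-Ck .$$
By Proposition 3.1, $\tau_k$ is a psh weight on $kK_{\mathscr F}+k_0A$.

For an upper bound, take a flow box whose plaques are unit balls, and put $\phi=-(r+1)\log(1-|w|^2)$. The Bergman kernel of the ball with weight $k\phi$ is at most $C(k+1)^re^{(k+1)\phi}$. Therefore, on this box,
$$\tau_k\le k\phi+r\log k!+C(k+1).$$

By compactness of normalized quasi-psh functions, the weights $(\tau_k-r\log k!)/k$ are uniformly bounded above on $X$. Their regularized upper limit $\varphi$ is a psh weight on $K_{\mathscr F}$, and $\varphi\ge\varphi'-C$.

Finally, for large $m$, Lemma 3.2 provides a nonzero $\sigma_L\in\mathcal H_L((m-1)\varphi'-\psi_A)$. Its products with sections of $A$ lie in $\mathcal H_L((m-1)\varphi)$. ∎

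From now on, $B=B((m-1)\varphi)$ and $\Phi=\log B$.

*Proof of Theorem B.* The weight $\Phi/m$ is psh. On almost every leaf $L$ it is strictly psh away from the zeros of $\sigma_L$, because $A$ is very ample. Take $T=dd^c\Phi/m$ and apply Proposition 2.1(1). ∎

## 4. The product structure

### 4.1. The null complement

In a flow box, let $P_0$ be evaluation and let $P_a$ be evaluation of $\partial/\partial w_a$. Let $h$ be the Gram matrix of these $r+1$ functionals on $\mathcal H_L((m-1)\varphi)$. Its entries are $B$, $B_a$, $B_{\bar b}$ and $B_{a\bar b}$. Put
$$J=\det h=B^{r+1}\det(\Phi_{a\bar b}).$$

By Proposition 3.1, $\log h(\xi,\xi)$ is psh for every holomorphic $\xi$. That is, $h$ is Griffiths seminegative. Its convolutions $h_\varepsilon$ are smooth and seminegative, and they decrease to $h$. Since $J>0$ almost everywhere, $\log J$ is a psh weight on $((r+1)m+1)K_{\mathscr F}$.

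By polarization, every leafwise derivative of $B$ is locally a linear combination of bounded psh functions. So all these derivatives lie in $L^\infty_{\rm loc}\cap W^{1,2}_{\rm loc}$.

**Proposition 4.1.** *If $\nu(K_{\mathscr F})=r$ and $K_{\mathscr F}$ is positive along the leaves, then $\mathscr F$ has a null complement.*

*Proof.* By Proposition 2.1(1), every closed positive $T\in c_1(K_{\mathscr F})$ has $\operatorname{rk}T_{ac}\le r$. Apply this to the average of $T$ and $dd^c\Phi/m$. It follows that every $T_{ac}$ vanishes on the kernel of $(dd^c\Phi)_{ac}$.

Let $\nabla$ be the Chern connection of $h$, and write $\nabla_jP_0=\gamma_j=\sum_i\gamma_j^iP_i$. The equations $\partial_jh(P_0,\cdot)=h(\gamma_j,\cdot)$ give $\Phi_{j\bar b}=\sum_a\gamma_j^a\Phi_{a\bar b}$. So the kernel is spanned by the fields
$$\partial_{z_j}-\sum_{a\ge1}\gamma_j^a\partial_{w_a}.$$
We must show that the $\gamma_j^a$ with $a\ge1$ are meromorphic.

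*Step 1: A curvature estimate.* We compute with $h_\varepsilon$, which is the matrix of leafwise derivatives of $B_\varepsilon$, and drop the subscript. For constant $\xi,\eta$ and arbitrary coordinate indices $j,k$, put
$$R_{j\bar k}(\xi,\eta)=h(\bar\partial_k\nabla_j\xi,\eta)=\partial_j\bar\partial_kh(\xi,\eta)-h(\nabla_j\xi,\nabla_k\eta).$$
In every direction $t$ we have $0\le R_{t\bar t}\le\partial_t\bar\partial_th$. Put $Q=\sum_jR_{j\bar j}(P_0,P_0)$. The Cauchy–Schwarz inequality, polarization in $t$, and the bound $|h^{-1}|\le C/J$ give
$$J|\bar\partial\gamma|\le C\,Q^{1/2}\Big(\sum_j\partial_j\bar\partial_j\operatorname{tr}h\Big)^{1/2}. \tag{4.1}$$

We have $\nabla_{w_a}P_0=P_a$. Hence $R_{j\bar k}(P_0,P_0)/B$ involves only the variables $z$, and it is the Schur complement of the leafwise block of $dd^c\Phi$. Up to a positive constant, it follows that
$$
\begin{aligned}
JQ\,dV&=B^{r+2}(dd^c\Phi)^{r+1}\wedge(dd^c|z|^2)^{q-1}\\
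&=\big(B(dd^cB)^{r+1}-(r+1)\,dB\wedge d^cB\wedge(dd^cB)^r\big)\wedge(dd^c|z|^2)^{q-1}.
\end{aligned}
$$

The functions $B_\varepsilon$ decrease to the bounded psh function $B$. By the Bedford–Taylor theorem, the last expression converges to a measure that puts no mass on pluripolar sets. On $\{B>0\}$ this measure is given by $\langle(dd^c\Phi)^{r+1}\rangle$, which vanishes since $\nu(K_{\mathscr F})=r$. Thus $J_\varepsilon Q_\varepsilon\to0$ in $L^1_{\rm loc}$. The sum in (4.1) is bounded in $L^1_{\rm loc}$, so
$$J_\varepsilon^{3/2}\,\bar\partial\gamma_\varepsilon\longrightarrow0\quad\text{in }L^1_{\rm loc}.$$

Also $h_\varepsilon\to h$ in $W^{1,2}_{\rm loc}$. Therefore, for every smooth function $\kappa$ vanishing near zero,
$$\bar\partial(\kappa(J)\gamma)=\gamma\,\bar\partial(\kappa(J)). \tag{4.2}$$

*Step 2: Removing the cutoff.* Let $T$ be positive along the leaves on a Zariski open set $U$. There
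$$T_{ac}(\partial_{z_j},\bar\partial_{z_j})\ge c\sum_{a\ge1}|\gamma_j^a|^2,$$
so $\gamma_j^a\in L^2_{\rm loc}(U)$. This is the only use of the positivity hypothesis.

Normalize so that $J<1/e$ locally. Since $\log J$ is psh, $\log(-\log J)$ lies in $W^{1,2}_{\rm loc}$. Truncating this function gives cutoffs $\kappa_i(J)\to1$ whose gradients tend to zero in $L^2_{\rm loc}$. By (4.2), the $\gamma_j^a$ are holomorphic on $U$.

On any flow box we have $J\gamma\in L^2_{\rm loc}$, and a small negative power of $J$ is locally integrable. So $\gamma_j^a\in L^p_{\rm loc}$ for some $p>0$, and hence $\gamma_j^a$ is meromorphic. The resulting subsheaf of $T_X$ extends across $\operatorname{Sing}\mathscr F$ by Levi's theorem. ∎

**Proposition 4.2.** *A null complement $\mathscr G$ is integrable. In local coordinates with $\mathscr F=\ker dz$ and $\mathscr G=\ker dw$, the coefficient of $B$ in the frame $(dw_1\wedge\dots\wedge dw_r)^m$ is independent of $z$. Moreover, $K_{\mathscr F}$ is positive along the leaves.*

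*Proof.* Let $\phi_1,\phi_2$ be psh weights on $K_{\mathscr F}$. The curvature of $\log(e^{\phi_1}+e^{\phi_2})$ dominates almost everywhere a positive multiple of $i\partial(\phi_1-\phi_2)\wedge\bar\partial(\phi_1-\phi_2)$. Thus $\partial(\phi_1-\phi_2)$ vanishes on $\mathscr G$.

We work where $\mathscr F$ and $\mathscr G$ are complementary subbundles. Let $\xi_j\in\mathscr G$ be the lift of $\partial_{z_j}$. For a fixed $j$, change the coordinates $w$ so that $\xi_j=\partial_{z_j}$. Then $BB_{j\bar b}=B_jB_{\bar b}$. Differentiating in $w$ gives $\partial_j\Phi_{a\bar b}=0$. Hence
$$\partial_j\log J=(r+1)\partial_j\Phi\quad\text{almost everywhere}.$$
The first paragraph, applied to $\Phi$ and $\log J$, gives
$$m\,\partial_j\log J=((r+1)m+1)\,\partial_j\Phi .$$
So $\partial_j\Phi=0$. As $B\in W^{1,2}_{\rm loc}$, the leafwise density $B$ is invariant under the complex flow of each $\xi_j$.

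It is then also invariant under $\xi=[\xi_j,\xi_k]$, which is tangent to $\mathscr F$. This means that $\xi\Phi+m\operatorname{div}\xi=0$. Applying $\bar\partial$ along a general plaque gives $\xi=0$. So $\mathscr G$ is integrable.

In product coordinates $B$ is now a function of $w$ alone, so it is a convergent sum of squared moduli of holomorphic functions. The same holds for $J$. At each zero of $J$, the Lelong number of $\log J$ is therefore at least a fixed constant. By Siu's theorem, $J>0$ on a dense Zariski open set. There $\Phi$ is smooth and strictly psh along the leaves. ∎

### 4.2. A global product

Assume now that $\mathscr F$ has a null complement $\mathscr G$. Fix a dense affine open set $U$ on which $T_X=\mathscr F\oplus\mathscr G$, $J>0$ and $v_0>0$.

**Proposition 4.3.** *There are connected complex manifolds $Y_1,Y_2$, a meromorphic map $\pi:M=Y_1\times Y_2\dashrightarrow X$, and an open set $\widetilde U\subset M$ with analytic complement, with the following properties.*

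1. *The map $\pi:\widetilde U\to U$ is a Galois covering. Its group $\Gamma$ lies in $\operatorname{Aut}(Y_1)\times\operatorname{Aut}(Y_2)$.*
2. *We have $\pi^{-1}\mathscr F=T_{Y_1}$, and every slice $Y_1\times\{z\}$ meets $\widetilde U$.*
3. *The density $\pi^*B$ is the Bergman kernel of a Hilbert space $\mathcal H$ of $m$-canonical forms on $Y_1$, and $\mathcal H$ separates $1$-jets.*
4. *For almost every $z$, the map $\pi(\cdot,z)$ is given by ratios of elements of $\mathcal H$.*

*Proof.* In a product chart $V\times T\subset U$, write $B=\|f(w)\|^2$. Here $f$ is a holomorphic $m$-canonical form with values in a Hilbert space, and its values span a dense subspace. By polarization, $f$ is unique up to a unique unitary map. So $f$ continues along all paths in $U$. Let $\widetilde U\to U$ be the covering defined by the kernel of its monodromy.

Identify two points of $\widetilde U$ if some isomorphism of their plaque germs carries $f$ to $f$. The quotient $Y_1$ is a complex manifold with the plaques as charts. It is Hausdorff by the identity theorem, since the projectivization of $f$ is an immersion on plaques. The quotient map $p_1$ has kernel $\mathscr G$, and $\Gamma$ acts on $Y_1$. Let $\mathcal H$ be the Hilbert space having the components of $f$ as an orthonormal basis.

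For almost every $z\in T$, the restrictions of $\mathcal H$ and $\mathcal H_{L_z}((m-1)\varphi)$ to $V$ have the same reproducing kernel, so they coincide. By Proposition 3.5, the inclusion $V\times\{z\}\to X$ is then given by ratios of elements of $\mathcal H$. It therefore extends meromorphically to $Y_1$. By Theorem 2.2, the chart extends to
$$\pi_T:Y_1\times T\dashrightarrow X .$$

Let $\Omega_T$ be the set on which $\pi_T$ is a local biholomorphism into $U$. Its complement is analytic. On $\Omega_T$, the pullback of $f$ is the single-valued form $f$ of $Y_1$. So $\pi_T$ lifts to a map $\tilde\pi_T:\Omega_T\to\widetilde U$, with $p_1\tilde\pi_T(y,z)=y$.

Let $x$ lie on the leaf of $\widetilde U$ through $z\in T$. Continue the coordinate $z$ along a leafwise path to $x$. The local inverse of $(p_1,z)$ is an analytic continuation of $\tilde\pi_T$. Hence
$$(p_1(x),z)\in\Omega_T,\qquad \tilde\pi_T(p_1(x),z)=x.$$
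So $p_1$ is injective on each leaf, and each leaf meets each $\mathscr G$-plaque at most once.

It follows that the $\mathscr G$-plaques are charts on the space $Y_2$ of leaves of $\widetilde U$. The map $\widetilde U\to Y_1\times Y_2$ is an open embedding. Its image over $T$ is $\Omega_T$, because the slices of $\Omega_T$ are connected. Thus the maps $\pi_T$ glue to $\pi$.

It remains to see that $Y_2$ is Hausdorff. Given $z\ne z'$, choose $y$ such that $(y,z)$ and $(y,z')$ both lie in $\widetilde U$. Disjoint neighbourhoods of these two points separate $z$ from $z'$. ∎

## 5. Automorphisms of the product

Let $G_1\subset\operatorname{Aut}(Y_1)$ be the subgroup preserving $B$. By polarization, it acts unitarily on $\mathcal H$. Put $G_2=\operatorname{Aut}(Y_2)$ and $G=G_1\times G_2$. Then $\Gamma\subset G$.

**Lemma 5.1.** *The group $G$ preserves a smooth volume form $\mu$ on $M$ for which $dd^c\log\mu$ is Kähler. In particular, $G$ is a Lie group acting properly.*

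*Proof.* On $Y_1$ we use $B^{1/m}$. For $Y_2$, fix a small coordinate ball $V\subset Y_1$. For $y\in V$ and $g\in G_2$, divide $(1,g)^*\pi^*v_0$ by $|dw_1\wedge\dots\wedge dw_r|^2$ and restrict to $\{y\}\times Y_2$. The resulting volume forms $v_{y,g}$ are locally uniformly bounded, by Lemma 2.4. The regularized supremum $\psi$ of their logarithms is a $G_2$-invariant psh weight on $K_{Y_2}$.

Given $z\in Y_2$, choose $y\in V$ with $(y,z)\in\widetilde U$. The slice $\widetilde U\cap(\{y\}\times Y_2)$ is Stein, being closed in a covering of $U$. Apply Lemma 3.2 to the weight $(k-1)\log v_{y,1}-\psi_A$ on this slice, with $k$ large and independent of $z$. Multiplying by sections of $A$ gives $k$-canonical forms that separate $1$-jets at $z$. They are $L^2$ for $(k-1)\psi$, so they extend to $Y_2$.

On $Y_2$ we may therefore use the $k$-th root of the Bergman kernel of $(k-1)\psi$. Then $G$ is a closed subgroup of the isometry group of $dd^c\log\mu$. ∎

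Let $S=S_1\times S_2$ be the identity component of $G$, and let $\mathfrak s$ be its Lie algebra. We regard elements of $\mathfrak s$ as holomorphic vector fields on $M$. The main task is to control their growth at $X\setminus U$.

### 5.1. The boundary

**Lemma 5.2.** *After blowing up outside $U$, we may assume that $D=X\setminus U$ has simple normal crossings and that the union $\Delta$ of its $\mathscr F$-invariant components has the following property. Let $h$ be a meromorphic map of maximal rank from an $n$-manifold to $X$. If the pullback of a local generator of $K_X+\Delta$ has a pole along a prime divisor $Z$, then $Z$ is $h^{-1}\mathscr F$-invariant.*

*Proof.* First make $D$ a simple normal crossing divisor. At a general point of a stratum $x_1=\dots=x_k=0$, expand a generator $\vartheta$ of $N^*$ in a logarithmic frame, as a series in $x_1,\dots,x_k$. The toric divisor $E_w$ of a positive integral weight $w$ is invariant exactly when the $w$-initial form of $\vartheta$ has nonzero residue along it. Equivalently, the contraction of this initial form with $\sum w_ix_i\partial_{x_i}$ is nonzero.

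The initial form is constant on each open cone of the normal fan of the Newton polyhedron. On that cone, vanishing of the contraction is a linear condition on $w$. So the non-invariant weights are the integral points of a finite union of relatively open rational cones.

Choose a regular projective subdivision of the cone complex of $D$ in which this set is a union of open cones. Then subdivide barycentrically. Each new open cone lies in the same old open cone as one of its rays. Hence a cone spanned by invariant rays contains only invariant weights. On the corresponding model, every toric divisor over a stratum of $\Delta$ is invariant.

Now let $h$ and $Z$ be as in the statement. Put $w_i=\operatorname{ord}_Z(x_i\circ h)$ for the components $x_i=0$ of $\Delta$ that contain $h(Z)$. Near a general point of $Z$, the map $h$ lifts to the weighted blow-up and sends $Z$ to $E_w$. The pole has nonzero residue, so $Z\to E_w$ has maximal rank. Since $E_w$ is invariant, so is $Z$. ∎

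**Proposition 5.3.** *Let $k\ge1$, and let $\tau\in\mathfrak s_{\mathbb C}^{\otimes k}$ span a $\Gamma$-invariant line. Then the tensor field $\sigma\in H^0(M,T_M^{\otimes k})$ induced by $\tau$ is zero.*

*Proof.* We work on the model of Lemma 5.2. Let $E$ be a component of $D$, and let $W$ be a small flow box at a general point of $E$, with $E=\{x_1=0\}$. We shrink $W$ when needed. Fix a $(\Delta,\delta)$-system $(s_j)$, of degree $d$ and with volume form $v$.

*Step 1: Bounds uniform in $G$.* If $E$ is invariant, let $W^*$ be the universal cover of $W\setminus E$, with coordinates $\zeta=\log x_1,x_2,\dots,x_n$. It maps to $\widetilde U$. For $g\in G$ we obtain a meromorphic map $\pi_g=\pi\circ g$ on $W^*$.

If $E$ is not invariant, put $W^*=W$. A loop around $E$ can be taken in a general leaf, where $f$ is single-valued. So $W\setminus E$ lifts to $\widetilde U$. Elements of $\mathcal H$ are bounded by multiples of $B^{1/2}$, so they are meromorphic across $E$. As $G_1$ preserves $\mathcal H$, Proposition 4.3(4) shows that $\pi_g$ extends meromorphically on almost every plaque. By Theorem 2.2, $\pi_g$ is meromorphic on $W^*$.

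In both cases the forms $\pi_g^*s_j$ are holomorphic on $W^*$. Indeed, by Lemma 5.2 a polar divisor $Z$ would be invariant. It would therefore meet the part of $W^*$ over $U$, and there it would be a union of open pieces of slices $Y_1\times\{z\}$. But $g$ permutes the slices, and each slice meets $\widetilde U$ densely. So $\pi_g(Z)\not\subset\Delta$, a contradiction.

By Lemma 2.4, the coefficients of $\pi_g^*s_j$ are bounded on $W^*$, uniformly in $g$.

*Step 2: Complex time.* Fix $\xi\in\mathfrak s$, and let $a_j(t,x)$ be the coefficient of $\pi_{\exp t\xi}^*s_j$ for real $t$. For $x$ in a small ball $K$ over $U$, the local complex flow extends $a_j$ holomorphically to some disc $|t|\le2t_0$. Expand
$$a_j(t_0\cos\alpha,x)=\sum_{l\ge0}a_{jl}(x)\cos l\alpha .$$
The $a_{jl}$ are holomorphic. They satisfy $|a_{jl}|\le C$ on $W^*$ and $|a_{jl}|\le Ce^{-l}$ on $K$.

The two-constants theorem gives $|a_{jl}(x)|\le Ce^{-l\eta(x)}$, with $\eta$ bounded below by a positive constant on compact sets. In the invariant case, harmonic measure in the half-plane gives $\eta(x)\ge c/|\zeta|$ on any strip where $\operatorname{Im}\zeta$ is bounded. Summing the series, we see that $a_j$ extends holomorphically to $|t|<c\eta(x)$.

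*Step 3: Growth of $\xi$.* If $E\not\subset\mathbf B_+(K_X+\Delta)$, then for arbitrarily small $\delta$ we can choose the system to be free and immersive at the general point of $E$.

Suppose that $E$ is not invariant. By Step 2, the Lie derivatives $L_\xi s_j$ are holomorphic on $W$. The ratios $s_i/s_j$ define a birational map, so $\xi$ is meromorphic along $E$. It has no pole if $E\not\subset\mathbf B_+(K_X+\Delta)$.

Suppose that $E$ is invariant. The functions $a_j$ define a meromorphic map $\Psi(t,x)$ to $X$. By analytic continuation from real $t$,
$$\partial_t\Psi=d_x\Psi(\xi(x)).$$
Restrict $x$ to a polydisc of fixed size in the $i$-th coordinate hyperplane through a point $x_0$, and restrict $t$ to $|t|<c/|\zeta(x_0)|$. This gives a map of $n$ variables. It pulls $s_j$ back to a form with the holomorphic coefficient $\pm a_j(\xi^i)^d$.

In the coordinates $(\zeta,x_2,\dots,x_n)$, the density of $v$ is comparable to $|x_1|^{2(\delta+b)}$, where $db$ is the multiplicity of $E$ in the base locus. Lemma 2.4 at the centre yields
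$$|\xi^i|\le C\,|\zeta|\,|x_1|^{-\delta-b}.$$
So $\xi$ has moderate growth on sectors. If $E\not\subset\mathbf B_+(K_X+\Delta)$, we may take $b=0$ and $\delta$ arbitrarily small.

*Step 4: Slopes.* Suppose that $\sigma\ne0$. It is a multivalued tensor on $U$ with scalar monodromy and moderate growth. So it spans a saturated line subsheaf $\mathscr L\subset T_X^{\otimes k}$.

At a general point of any prime divisor $E=\{x_1=0\}$ of $X$, the tensor $\sigma$ is $x_1^{c_E}$ times a generator of $\mathscr L$. By Step 3, $\operatorname{Re}c_E\ge0$ unless $E\subset\mathbf B_+(K_X+\Delta)$. The residue formula for the logarithmic connection making $\sigma$ flat gives $c_1(\mathscr L)=\sum c_E[E]$. With $\theta=\langle(K_X+\Delta)^{n-1}\rangle$, Proposition 2.1(2) gives $\theta\cdot\mathscr L\ge0$.

Maximal slopes with respect to a movable class add under tensor products [GKP16]. So the maximal destabilizing subsheaf $\mathscr S\subset T_X$ has nonnegative $\theta$-slope. The bracket $\Lambda^2\mathscr S\to T_X/\mathscr S$ then vanishes for reasons of slope. Thus $\mathscr S$ is a foliation or all of $T_X$.

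By Theorem B, or by the bigness of $K_X$, we have $\nu(K_{\mathscr S})\ge1$. Hence $\theta\cdot K_{\mathscr S}>0$, a contradiction. ∎

### 5.2. The symmetric factor

**Proposition 5.4.** *There are bounded symmetric domains $D_i$ and biholomorphisms $Y_i\cong D_i\times Y_i'$ under which $S_i=\operatorname{Aut}^0(D_i)$, acting trivially on $Y_i'$.*

*Proof.* *Step 1: $\mathfrak s$ is semisimple.* We use Nadel's idea of producing a polyvector field [Nad90]. If $\mathfrak s$ is not semisimple, it has a nonzero abelian ideal $\mathfrak a$ preserved by all automorphisms.

The action lifts to the Hermitian line bundle $(K_M,\mu)$, so it has an equivariant moment map. The $\mathfrak a$-orbits are therefore isotropic, and hence totally real.

At a point where the orbit dimension is maximal, let $\xi\in\mathfrak a$ vanish. Its linearization is skew-symmetric, kills the tangent space of the orbit, and has image in that space. So the linearization is zero, and the Killing field $\xi$ is zero.

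Thus a basis of $\mathfrak a$ is $\mathbb C$-linearly independent at this point. Its wedge product contradicts Proposition 5.3.

*Step 2: General orbits are complex.* Let $\mathfrak h_x$ be the kernel of $\mathfrak s_{\mathbb C}\to T_xM$. Apply Proposition 5.3 to the $\operatorname{Aut}(\mathfrak s_{\mathbb C})$-invariant elements of $\operatorname{Sym}^k\mathfrak s_{\mathbb C}$, for $k\ge1$. Viewed as polynomials, they all vanish on the Killing orthogonal $\mathfrak h_x^\perp$. Their common zero set is the nilpotent cone, so $\mathfrak h_x^\perp$ consists of nilpotent elements.

The Killing form then vanishes on $\mathfrak h_x^\perp$. So $\mathfrak h_x^\perp$ is contained in $\mathfrak h_x$, and is an ideal there. A subalgebra whose orthogonal is a subalgebra of nilpotent elements is parabolic [Bbk, VIII, §10, Theorem 1]. Hence $\mathfrak h_x$ is parabolic.

Where $\dim\mathfrak h_x$ is minimal, $x\mapsto\mathfrak h_x$ is an equivariant holomorphic map to a flag variety. It maps $\mathfrak s_{\mathbb C}\cdot x$ isomorphically onto the tangent space. The union of the open $S$-orbits of the flag variety is dense, and over it $\mathfrak s\cdot x=\mathfrak s_{\mathbb C}\cdot x$.

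So on a dense open subset of $M$ the $S$-orbits are complex submanifolds. Together with the fibres of the flag map, they give local product coordinates in which $\mathfrak s$ acts on the first factor only.

*Step 3: Splitting.* In these coordinates the invariant form $\mu$ is a product. So each of these orbits is a Kähler manifold of negative Ricci curvature, homogeneous under the semisimple group $S$. The action on it is effective, by the local product structure.

By [Bor54], a homogeneous Kähler manifold of a semisimple group is a bundle of flag manifolds over a bounded symmetric domain. Negative Ricci curvature forces the fibre to be a point. Hence the orbit is a bounded symmetric domain $S/K$, where $S$ is its connected automorphism group and $K$ is a maximal compact subgroup.

Every stabilizer is compact and contains a conjugate of the principal stabilizer $K$. So every stabilizer is conjugate to $K$. By the slice theorem, $S/K\times M^K\to M$ is a diffeomorphism. It is holomorphic on a dense open set, hence everywhere. Since $S=S_1\times S_2$, both $Y_i$ split as claimed. ∎

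## 6. The classification

*Proof of Theorem A.* The implication (1)⇒(2) is Proposition 4.1.

**(2)⇒(3).** *Step 1: The lattice.* The measure $\bar v=\sup_{g\in G}g^*\pi^*v_0$ is $G$-invariant, and it is positive on $\widetilde U$. Apply Lemma 2.4 on the universal covers of punctured polydiscs in $U$. This shows that $\bar v$ has at most Poincaré growth along $X\setminus U$. Hence $\Gamma\backslash M$ has finite $\bar v$-volume.

Let $\Lambda=\Lambda_1\times\Lambda_2$ be the centralizer of $S$ in $G$. It is discrete and acts trivially on $\mathbb D=D_1\times D_2$. It acts faithfully and properly on $Y_1'\times Y_2'$. The group $S\times\Lambda$ has finite index in $G$, because $S$ has finite outer automorphism group. Put
$$\Gamma'=\Gamma\cap(S\times\Lambda),\qquad\Gamma_S=\Gamma\cap S,\qquad\Gamma_\Lambda=\Gamma\cap\Lambda .$$

Choose a nonempty open set $O\subset Y_1'\times Y_2'$ whose $\Lambda$-translates are disjoint. Then $\Gamma'\backslash M$ contains disjoint copies of $(\Gamma_S\backslash\mathbb D)\times O$, one for each coset of the image of $\Gamma'$ in $\Lambda$. So $\Gamma_S$ is a lattice in $S$, and the image of $\Gamma'$ has finite index in $\Lambda$.

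The image of $\Gamma'$ in $S$ normalizes $\Gamma_S$. By Borel's density theorem, it contains $\Gamma_S$ with finite index. Therefore $\Gamma_S\times\Gamma_\Lambda$ has finite index in $\Gamma$, and $\Gamma_\Lambda$ has finite index in $\Lambda$.

Pass to the subgroup $\Gamma_0\times(\Gamma\cap\Lambda_1)\times(\Gamma\cap\Lambda_2)$, where $\Gamma_0\subset\Gamma_S$ has finite index and is a torsion-free product of irreducible lattices. We obtain a finite étale cover $U'$ of $U$ that is open, with analytic complement, in a product of normal spaces
$$N=N_0\times N_1\times N_2,\qquad N_0=\Gamma_0\backslash\mathbb D,\quad N_i=(\Gamma\cap\Lambda_i)\backslash Y_i' .$$
Each irreducible factor of $N_0$ of real rank one is tangent to $\mathscr F$ or to $\mathscr G$. Move it into $N_1$ or $N_2$ accordingly. The remaining lattice is arithmetic by Margulis's theorem, so $N_0$ is quasi-projective by the Baily–Borel theorem.

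*Step 2: The product is algebraic.* Let $X'$ be a smooth compactification of $U'$. It is of general type. The identity of $U'$ extends to a meromorphic map $N\dashrightarrow X'$, because $\pi$ is meromorphic and $\mathbb C(X')$ is finite over $\mathbb C(X)$.

Fix $i\in\{0,1,2\}$. Send $(x,x')\in U'\times U'$ to the point of $N$ whose $i$-th coordinate is that of $x$ and whose other coordinates are those of $x'$. This defines a generically submersive meromorphic map $U'\times U'\dashrightarrow X'$. It is rational by Theorem 2.3.

Fixing a general $x'$ gives a rational map $X'\dashrightarrow X'$. It identifies two general points exactly when their $i$-th coordinates agree. Let $Z_i$ be a resolution of its image. Then $X'\dashrightarrow Z_0\times Z_1\times Z_2$ is generically injective, and the dimensions agree, so it is birational.

In particular, $Z_0$ is of general type. The induced meromorphic map $N_0\dashrightarrow Z_0$ is then birational, by Theorem 2.3 again. So $\mathscr F$ is standard.

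**(3)⇒(1).** We may assume that $\Gamma$ is neat. Let $P$ be the product of $Z_1\times Z_2$ with a smooth projective toroidal compactification of $\Gamma\backslash(D_1\times D_2)$. Let $\mathscr F'$ be the pullback of $\mathscr F$ to $P$.

By [Mum77], $T_{D_1}$ extends to a direct summand of the logarithmic tangent bundle. The dual $\overline K$ of its determinant is represented by the Bergman form of $D_1$, which extends as a positive current with zero Lelong numbers. The powers of this form represent the powers of $\overline K$. Thus $\overline K$ is nef of numerical dimension $\dim D_1$.

Choose an ample divisor $H$ on $Z_1$ with $H-K_{Z_1}$ effective. Then $L=H+\overline K$ is nef, $\nu(L)=r$, and $L-K_{\mathscr F'}$ is effective.

Choose a smooth model $X$ such that $\phi:P\dashrightarrow X$ contracts no divisor. The differential of $\phi$ shows that $K_{\mathscr F'}-\phi^*K_{\mathscr F}$ is effective. So, for every ample $A$,
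$$h^0(X,kK_{\mathscr F}+A)\le h^0(P,kL+\phi^*A)=O(k^r).$$
Together with Theorem B, this gives $\nu(K_{\mathscr F})=r$.

The class $c_1(L)$ contains a positive current whose generic kernel is $\mathscr G'=T_{Z_2}\oplus T_{D_2}$. By Proposition 2.1(1), the absolutely continuous part of every positive current in $c_1(L)$ vanishes on $\mathscr G'$. The same then holds for $\phi^*T$, for every closed positive $T\in c_1(K_{\mathscr F})$.

Taking $T$ from Theorem B shows that $\mathscr G'$ is the pullback of $\ker T_{ac}$, so $\mathscr G'$ descends to $X$. The resulting subsheaf is a null complement. By Proposition 4.2, $K_{\mathscr F}$ is positive along the leaves. ∎

*Proof of Corollary 1.3.* Let $\omega'$ be the pullback of the Kähler form. The weight $\log(\omega'|_{\mathscr F})^r$ on $K_{\mathscr F}$ is locally bounded above, and it is smooth on a dense Zariski open set. It is psh, because curvature decreases in holomorphic subbundles. Its curvature along a leaf is minus the Ricci form of that leaf, which is positive by the curvature hypotheses. So $K_{\mathscr F}$ is positive along the leaves, and Theorems A and B apply. ∎

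We end with two questions.

**Question 1.** On a variety of general type, does $\nu(K_{\mathscr F})=\operatorname{rk}\mathscr F$ alone imply that $\mathscr F$ is standard? By the proof of Proposition 4.1, it would suffice to show that the functions $\gamma_j^a$ are locally square integrable on a dense Zariski open set.

**Question 2.** Suppose that $\operatorname{rk}\mathscr F<\nu(K_{\mathscr F})<\dim X$. Do the null directions of $K_{\mathscr F}$ form a holomorphic foliation?
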